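\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\calo}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
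\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Resolution of singularities\\[3mm] for hyperholomorphic connections}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $F$ be a reflexive sheaf on a hyperk\"ahler manifold $M$, with a Hermitian metric whose curvature is $SU(2)$-invariant and locally square-integrable. Making no assumption on the singular set $Z$, we prove that $F$ is locally isomorphic to its tangent cone, which is the cone over a possibly singular instanton on a quaternionic projective space. The set $Z$ is stratified by hyperk\"ahler submanifolds, along which $F$ is locally a product. After the strata are blown up, $F|_{M\setminus Z}$ extends to a vector bundle, and the metric extends to a real analytic Hermitian metric on this bundle. In particular, the curvature is $O(\dist(\cdot,Z)^{-2})$, and all Chern--Weil forms are locally integrable.
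\end{abstract}

{\small\tableofcontents}

\section{Introduction}

By a theorem of Bando and Siu \cite{BS}, a stable reflexive sheaf on a compact K\"ahler manifold has a canonical Yang--Mills connection. The connection is defined only where the sheaf is locally free, and near the other points it can behave badly. Its curvature may concentrate at scales much smaller than the distance to the singular set, and its tangent cone may be flat although the sheaf is singular.

We show that none of this happens for hyperholomorphic sheaves. Their connections are smooth connections on a canonical blow-up of the base.

\subsection{Hyperholomorphic sheaves}

Let $(M,I,J,K,g)$ be a hyperk\"ahler manifold of real dimension $4n$, not necessarily compact. The group $SU(2)$ of unit quaternions acts on differential forms. A 2-form is invariant exactly when it has type $(1,1)$ for every induced complex structure $L\in\HH$, $L^2=-1$.

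\begin{definition}\label{def:hh}
A {\bf hyperholomorphic sheaf} is a reflexive coherent sheaf $F$ on $(M,I)$, together with a Hermitian metric $h$ defined outside the singular set $Z=\Sing F$, such that the curvature $\Theta$ of the Chern connection $\nabla$ is $SU(2)$-invariant and lies in $L^2_{loc}(M)$.
\end{definition}

This is Verbitsky's notion of an admissible hyperholomorphic connection. When $M$ is compact, a stable reflexive sheaf has such a metric if and only if $c_1$ and $c_2$ are $SU(2)$-invariant \cite[Theorem 3.19]{V1}. For generic $I$, this covers all stable reflexive sheaves. The connection determines a reflexive sheaf $F_L$ on $(M,L)$ for every induced complex structure $L$.

The difficulty in working with these objects is the lack of control near $Z$. In \cite{V2}, Verbitsky proves that an $SU(2)$-invariant curvature forces polystability even when no $L^2$-bound is known. That paper is guided by the expectation that curvature integrals of a singular connection have a cohomological meaning, and it obtains an estimate on the curvature when $Z$ is finite. The underlying question is what a hyperholomorphic connection looks like near its singular set. We answer it for all admissible connections.

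\subsection{Cones and resolution}

The model singularities come from the twistor fibration $\C\PP^{2n-1}\to\HH\PP^{n-1}$, $n\geq2$.

\begin{definition}
A {\bf quaternionic instanton} is a reflexive sheaf $E$ on $\C\PP^{2n-1}$, with a Hermitian metric on its regular part, whose Chern connection has square-integrable curvature and is pulled back from an open subset of $\HH\PP^{n-1}$. The {\bf cone} $C(E)$ is the sheaf on $\C^{2n}=\HH^n$ associated with the graded module $\bigoplus_kH^0(E(k))$.
\end{definition}

With the pulled back metric, $C(E)$ is a hyperholomorphic sheaf on $\HH^n$. Our first theorem says that there are no other singularities. For $x\in M$, consider the values at $x$ of the local holomorphic vector fields which lift to derivations of $F$. Let $c(x)$ be the complex codimension of this subspace of $T_xM$, and put $M_c=\{x\mid c(x)=c\}$.

\begin{theorem}\label{thm:A}
Let $(F,h)$ be a hyperholomorphic sheaf on $M$.
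\begin{description}
\item[(i)] The tangent cone of $\nabla$ at $x\in Z$ is the cone over a quaternionic instanton $E_x$. For every induced complex structure $L$, there are holomorphic coordinates on $(M,L)$, centred at $x$, in which $F_L\cong C(E_x)$.
\item[(ii)] The set $M_0$ is $M\setminus Z$. Every other non-empty $M_c$ is a locally closed hyperk\"ahler submanifold of even complex codimension $c\geq4$. Near each of its points, $F$ is the pull-back of a cone by a holomorphic submersion to $\C^c$.
\end{description}
\end{theorem}

This is proven in Theorem \ref{thm:cone} and Subsection \ref{ss:strata}. The main result of the paper concerns the metric.

\begin{theorem}\label{thm:B}
Let $(F,h)$ be a hyperholomorphic sheaf on $M$. In order of decreasing $c>0$, blow up the strict transform of the closure of $M_c$ in $(M,I)$. Denote the result by $\sigma:\tilde M\to M$. Then all the centres are smooth, and $\sigma^{-1}(Z)$ is a divisor with simple normal crossings. The bundle $F|_{M\setminus Z}$ extends to a holomorphic vector bundle $\tilde F$ on $\tilde M$ with $\sigma_*\tilde F=F$, and $h$ extends to a real analytic, positive definite Hermitian metric on $\tilde F$.
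\end{theorem}

The proof is completed in Section \ref{sec:metric}, where we also deduce the following.

\begin{corollary}\label{cor:C}
Let $(F,h)$ be a hyperholomorphic sheaf on $M$.
\begin{description}
\item[(i)] Locally on $M$, one has $|\Theta|\leq C\dist(\cdot,Z)^{-2}$. Hence no bubbling occurs in the tangent cones of $\nabla$, and $\Theta\in L^p_{loc}(M)$ for all $p<4$. Both exponents are optimal.
\item[(ii)] Every Chern--Weil form of $\nabla$ is locally integrable and closed as a current on $M$. If $M$ is compact, its class is $SU(2)$-invariant, and equals the push-forward of the corresponding characteristic class of $\tilde F$.
\end{description}
\end{corollary}

\subsection{Earlier work}

Isolated singularities of hyperholomorphic sheaves were studied by Verbitsky in \cite{V1}. In that case the local $\C^*$-action, the desingularization of the sheaf by one blow-up, and the relation to instantons on $\HH\PP^{n-1}$ are due to him. Twistor deformations of sheaves with such singularities are also studied in \cite{MM}. Our proofs do not use these results. As far as we know, the regularity of the metric in Theorem \ref{thm:B} is new even when $Z$ is a point.

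The idea that hyperk\"ahler singularities are homogeneous goes back to Verbitsky's work on singular hyperk\"ahler varieties \cite{V3}. Theorem \ref{thm:A} is also a counterpart, for sheaves, of Kaledin's conjecture that symplectic singularities are conical (see \cite{XZ,O}).

Tangent cones of arbitrary admissible Yang--Mills connections were determined by Chen and Sun \cite{CS1,CS2}, after Tian \cite{T} and Jacob, S\'a Earp and Walpuski \cite{JSW}. In general the cone is only the reflexive hull of a degeneration of the sheaf. For instance, \cite{CS1} contains a singular sheaf on $\C\PP^3$ whose tangent cones are flat and have a non-empty bubbling set. Thus our results fail for general Yang--Mills connections. From this theory we use only the existence of one tangent cone along a subsequence.

Two further ideas are borrowed. Simpson \cite{Sim} observed that the formal neighbourhood of a twistor line carries a mixed twistor structure. The uniqueness statement of Lemma \ref{lem:unique} is an easy case of the uniqueness of optimal extensions in \cite{CS3}.

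\subsection{Contents}

\begin{itemize}
\item Section \ref{sec:prelim} recalls extension theorems and the twistor transform. We note that $h$ has a meromorphic continuation to the complexification of $M$.

\item In Section \ref{sec:tangent}, this is used to show that $\nabla$ converges to its tangent cone at a polynomial rate in generic directions. As a result, the twistor transform of $F$ extends across most of the exceptional divisor of the blow-up of a twistor line.

\item In Section \ref{sec:homog}, we prove that $F$ is isomorphic to its tangent cone. The obstructions to lifting a section of the cone are maps $\calo(-k)\to\calo(-l)$ on the twistor line, with $k<l$, and so they vanish.

\item Section \ref{sec:conical} is pure complex geometry. It gives a canonical resolution for any sheaf which is locally a cone of a suitable kind.

\item In Section \ref{sec:metric}, we show that the resolved bundle is trivial on the relevant degenerations of twistor lines. This removes the poles of $h$.
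\end{itemize}

\section{Reflexive sheaves and twistor spaces}\label{sec:prelim}

\subsection{Extension theorems}

We use the standard properties of reflexive sheaves on complex manifolds \cite[Ch.~II]{OSS}. Such a sheaf is locally free outside codimension 3, and its sections extend uniquely across analytic sets of codimension at least 2.

\begin{theorem}\label{thm:BS}
Let $Y$ be a complex manifold, and $A\subset Y$ a closed set of locally finite Hausdorff measure in real codimension 4. Let $B$ be a Hermitian holomorphic bundle on $Y\setminus A$ with curvature $\Theta\in L^2_{loc}(Y)$. Then the direct image of $B$ is a reflexive coherent sheaf on $Y$. If $Y$ is K\"ahler and $\Lambda\Theta=0$, the metric extends to a smooth metric wherever this sheaf is locally free.
\end{theorem}

\begin{proof} See \cite[Theorem 2]{BS}. \end{proof}

\begin{theorem}\label{thm:ST}
Let $A$ be an analytic subset of codimension at least 3 in a complex manifold $Y$, let $j:Y\setminus A\to Y$ be the inclusion, and let $\cV$ be a holomorphic bundle on $Y\setminus A$. Then $j_*\cV$ is coherent and reflexive, and $R^1j_*\cV$ is coherent.
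\end{theorem}

\begin{proof} See \cite{FG,Siu} for $j_*$, and \cite{ST} for $R^1j_*$. \end{proof}

\subsection{The twistor transform}\label{ss:twistor}

We follow \cite{HKLR,KV}. The induced complex structures form a sphere $\PP^1$. The {\bf twistor space} $X=\Tw(M)$ is $M\times\PP^1$, with the complex structure in which the projection $\pi:X\to\PP^1$ and the curves $\ell_x=\{x\}\times\PP^1$ are holomorphic, and $\pi^{-1}(L)=(M,L)$. The involution $\iota(x,L)=(x,-L)$ is antiholomorphic. We write $M$ for $(M,I)$ and $\overline M$ for $(M,-I)$.

Let $V$ be a quaternionic Hermitian vector space and $W=(V,I)$. Then $\Tw(V)$ is the total space of $W\otimes\calo(1)$, and we have a holomorphic submersion
\[ q:\Tw(V\setminus0)\to\PP(W). \]
The operator $J$ induces an antiholomorphic involution $\tau$ of $\PP(W)$ without fixed points, and $q\iota=\tau q$. The line through $w$ and $\tau w$ is called a {\bf real line}. The real lines are the fibres of $\PP(W)\to\PP_\HH(V)=(V\setminus0)/\HH^*$, and $q$ maps $\ell_v$ isomorphically onto the real line over $\HH v$. All this is compatible with quaternionic subspaces and quotients of $V$. For any $M$, the normal bundle of $\ell_x$ is $\Tw(T_xM)$.

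Now let $(F,h)$ be a hyperholomorphic sheaf, and $B=F|_{M\setminus Z}$. For each $L$, the curvature has type $(1,1)$ and satisfies $\Lambda_L\Theta=0$. Theorem \ref{thm:BS} extends $(B,\nabla^{0,1}_L)$ to a reflexive sheaf $F_L$. If $F_L$ is locally free at a point, the connection extends smoothly there, and then $F$ is locally free too. Hence $\Sing F_L=Z$.

The pull-back of $(B,\nabla)$ to $\Tw(M\setminus Z)$ is holomorphic. Its reflexive extension $\cF$ to $X$ is the {\bf twistor transform} of $F$. There are natural maps $\cF|_{(M,L)}\to F_L$, which are isomorphisms wherever $\cF$ is locally free. Therefore $\Sing\cF=Z\times\PP^1$. The metric identifies $\cF$ with $\iota^*\overline{\cF^*}$, and $F_{-I}$ with $\overline{F^*}$.

\subsection{Meromorphic continuation of the metric}\label{ss:mero}

Fix $x\in M$. The normal bundle of $\ell_x$ is $\calo(1)^{2n}$. Hence the holomorphic sections of $\pi$ close to $\ell_x$ are parametrized, through their values at $I$ and $-I$, by a connected neighbourhood $\Sec$ of $(x,x)$ in $M\times\overline M$. The point $(y,y)$ corresponds to $\ell_y$. Let $e:\Sec\times\PP^1\to X$ be the evaluation map, and $\pr$ the projection to $\Sec$.

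Let $\Sec^\circ$ consist of the sections which miss $\Sing\cF$ and on which $\cF$ is trivial. It contains $(y,y)$ for $y\notin Z$. Its complement is a proper analytic subset, namely the union of $\pr(e^{-1}\Sing\cF)$ and the support of $R^1\pr_*(e^*\cF\otimes\calo(-1))$. Here we use that $\cF$ has degree zero on the sections which miss $\Sing\cF$, since they form a connected family.

The fibres of a trivial bundle on $\PP^1$ are canonically identified. Comparing the fibres over $I$ and $-I$, we get an isomorphism
\begin{equation}\label{eq:P}
P:\ \pr_1^*F\longrightarrow\pr_2^*\overline{F^*}\qquad\text{on }\Sec^\circ.
\end{equation}
On the diagonal, $P$ is the map $s\mapsto h(s,\cdot)$.

\begin{lemma}\label{lem:mero}
For sections $s,s'$ of $F$ near $x$, the function $\langle Ps,\overline{s'}\rangle$ is meromorphic near $(x,x)$. In particular, $h(s,s')$ is a quotient of two functions which are real analytic near $x$.
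\end{lemma}

\begin{proof}
The sheaf $\pr_*e^*\cF$ is coherent. Evaluation at $I$ and $-I$ gives morphisms $a$ and $a'$ from it to the two sides of \eqref{eq:P}, defined on all of $\Sec$. On $\Sec^\circ$ they are isomorphisms, and $P=a'a^{-1}$. Thus $fs=a(u)$ for some non-zero germ $f$ of a holomorphic function and some local section $u$. Then $\langle Ps,\overline{s'}\rangle=\langle a'u,\overline{s'}\rangle/f$. The diagonal is maximally totally real, so $f$ does not vanish on it identically.
\end{proof}

\section{The tangent cone}\label{sec:tangent}

In this section and the next, we fix $x\in Z$, and put $V=T_xM$ and $W=(V,I)$. The exponential map identifies a neighbourhood of $x$ with a ball in $V$. Let $r$ be the distance to $x$, and $\xi=r\partial_r$.

\subsection{Convergence in generic directions}

Denote by $\nabla_s$ the pull-back of $\nabla$ under the dilation $v\mapsto sv$. The following theorem holds for any admissible Yang--Mills connection on a K\"ahler manifold.

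\begin{theorem}\label{thm:tian}
The connections $\nabla_s$ have locally uniformly bounded energy on $V$ as $s\to0$. Choose $s_i\to0$ such that the energy densities converge to a measure $\mu$. Let $\Sigma$ be the union of the tangent cone of $Z$ and the set where $\mu$ has positive density in real codimension 4. Then $\Sigma$ is a complex algebraic cone of codimension at least 2. On $V\setminus\Sigma$, a subsequence of $\nabla_{s_i}$ converges locally smoothly, up to gauge. The curvature of the limit lies in $L^2_{loc}(V)$ and is annihilated by contraction with $\xi$.
\end{theorem}

\begin{proof}
See \cite[Theorem 4.3.3 and Lemma 5.3.1]{T}, and the accounts in \cite[\S2.1]{CS1} and \cite[\S2.1]{CS2}. The last reference allows an arbitrary singular set. Holomorphic and exponential coordinates give the same limits.
\end{proof}

The definition of $\Sigma$ does not involve the complex structure. So $\Sigma$ is a complex cone for every $L$, and hence it is $\HH^*$-invariant. Put $Q=(V\setminus\Sigma)/\HH^*$.

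\begin{proposition}\label{prop:rate}
There is a Hermitian bundle with a connection on $Q$ whose pull-back $(B_0,\nabla_0)$ to $V\setminus\Sigma$ has the following properties. Its curvature is $SU(2)$-invariant and lies in $L^2_{loc}(V)$. Over any compact set of directions outside $\Sigma$, and for small $r$, radial parallel transport identifies $B$ with $B_0$, and
\[ \nabla-\nabla_0=O(r^\epsilon) \]
for some $\epsilon\in(0,1)$. This estimate holds with all derivatives, in the cylindrical metric $r^{-2}g$.
\end{proposition}

\begin{proof}
Choose sections of $F$ near $x$ which form a frame on a dense open set, and compute the curvature in this frame. The metric $g$ is real analytic. By Lemma \ref{lem:mero}, the functions $r^4|\Theta|^2$ and $r^2|\xi\hook\Theta|^2$ are quotients of real analytic functions near $x$. They are continuous off $Z$, so near $x$ their graphs over $M\setminus Z$ are subanalytic in $M\times\mathbb{RP}^1$.

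Let $N$ be a closed ball in the unit sphere of $V$, disjoint from $\Sigma$. For small $s$, the set $sN$ misses $Z$. The functions
\[ m_0(s)=\sup_{sN}r^4|\Theta|^2,\qquad m_1(s)=\sup_{sN}r^2|\xi\hook\Theta|^2 \]
are globally subanalytic. So each of them either vanishes near $0$, or is asymptotic to a multiple of a rational power of $s$ (see \cite{DM}). By Theorem \ref{thm:tian}, $m_0$ is bounded and $m_1$ tends to zero along a sequence. Therefore $m_0$ is bounded near $0$, and $m_1=O(s^{4\epsilon})$ for some $\epsilon\in(0,1)$.

In the cylindrical metric, this says that $\Theta=O(1)$ and $\xi\hook\Theta=O(r^{2\epsilon})$. After shrinking $N$, the interior estimates for the Yang--Mills equation bound all covariant derivatives of $\Theta$. The interpolation inequality $\|f\|_{C^k}^2\leq C\|f\|_{C^0}\|f\|_{C^{2k}}$ then shows that all covariant derivatives of $\xi\hook\Theta$ are $O(r^\epsilon)$.

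Take a unitary frame which is parallel along the rays. The connection matrix $A$ has no radial component, and $r\partial_rA=\xi\hook\Theta$. Integrating, and using induction on $k$, we get $A=A_0+O(r^\epsilon)$ in $C^k$ for all $k$, with $A_0$ independent of $r$. The transition functions between such frames are constant along the rays. Hence the matrices $A_0$ define a Hermitian bundle with a connection $(B_0,\nabla_0)$ on $V\setminus\Sigma$, which is the limit of $\nabla_s$ as $s\to0$. Its curvature $\Theta_0$ is $SU(2)$-invariant, and lies in $L^2_{loc}(V)$ by Theorem \ref{thm:tian}.

Finally, $\Theta_0(L\xi,\cdot)=-\Theta_0(\xi,L\,\cdot)=0$ for all $L$. So the tangent spaces to the $\HH^*$-orbits lie in the kernel of $\Theta_0$. The orbits are connected and simply connected, and therefore $(B_0,\nabla_0)$ descends to $Q$.
\end{proof}

Let $S=\PP(\Sigma)\subset\PP(W)$. Pull the bundle on $Q$ back to $\PP(W)\setminus S$, and call the result $E^\circ$. Its curvature has type $(1,1)$, because this is true after a further pull-back by the holomorphic submersion $q$. Thus $E^\circ$ is a holomorphic bundle, trivial on the real lines which miss $S$.

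\subsection{Blowing up a twistor line}

Let $b:\hat X\to X$ be the blow-up of $\ell_x$. Since the normal bundle is $W\otimes\calo(1)$, the exceptional divisor and its conormal bundle are
\begin{equation}\label{eq:conormal}
D=\PP(W)\times\PP^1,\qquad \calo(-D)|_D=\calo(1)\boxtimes\calo(-1).
\end{equation}
Let $T\subset\hat X$ be the union of $S\times\PP^1$ and the closure of $(Z\setminus x)\times\PP^1$. It is an analytic set of codimension at least 3. Since $\Sigma$ contains the tangent cone of $Z$, we have $T\cap D=S\times\PP^1$.

\begin{proposition}\label{prop:ext}
The sections of $\cF$ whose norm is locally bounded near $D$ form a holomorphic bundle $\cV$ on $\hat X\setminus T$. Its restriction to $D\setminus T$ is $E^\circ\boxtimes\calo$.
\end{proposition}

\begin{proof}
Near a point of $D\setminus T$, take coordinates $(t,w_1,\dots,w_{2n})$ on $\hat X$ with $D=\{t=0\}$. Choose a unitary frame near the image of this point in $Q$. By Proposition \ref{prop:rate}, it gives a smooth unitary frame of $\cF$ on $\{t\neq0\}$. Write the holomorphic structure in this frame as
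\[ \bar\partial+\alpha\,d\bar t+\sum_k\beta_k\,d\bar w_k, \]
and let $\beta_k^0(w)$ be the corresponding coefficients for $E^\circ\boxtimes\calo$. We claim that
\begin{equation}\label{eq:ab}
\alpha=O(|t|^{\epsilon-1}),\qquad \beta_k-\beta^0_k=O(|t|^\epsilon),
\end{equation}
together with all derivatives in $w$ and $\bar w$.

Indeed, both $(|t|,\arg t,w)$ and $(r,v/|v|,L)$ are smooth coordinates on the real oriented blow-up of $X$ along $\ell_x$. On this manifold with boundary, $r/|t|$ is smooth and positive. The fields $\bar t\partial_{\bar t}$, $\partial_{w_k}$, $\partial_{\bar w_k}$ are smooth and tangent to the boundary. So they are combinations, with smooth coefficients, of $r\partial_r$ and of vector fields on the unit sphere and on $\PP^1$. The projection to $Q$ is smooth up to the boundary, where it does not depend on $\arg t$. Hence $\nabla_0$ contributes $O(|t|)$ to $\bar t\alpha$ and to $\beta_k-\beta_k^0$, while $\nabla-\nabla_0$ contributes $O(|t|^\epsilon)$. This proves \eqref{eq:ab}.

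Choose $p>2$ with $p(1-\epsilon)<2$, and let $\Delta$ be a small disc in the $t$-plane. Then $w\mapsto\alpha(\cdot,w)$ is a smooth map to $L^p(\Delta)$, with small norm. The Cauchy transform, with its value at $0$ subtracted, is a bounded operator $\mathcal C:L^p(\Delta)\to C^0(\overline\Delta)$. Solve $u=1-\mathcal C(\alpha u)$ by iteration. The solution is an invertible matrix, continuous together with all its derivatives in $w,\bar w$, and smooth for $t\neq0$. It satisfies $\partial_{\bar t}u+\alpha u=0$ and $u(0,w)=1$.

After the change of frame by $u$, the coefficient of $d\bar t$ vanishes, and the other coefficients become
\[ \beta_k'=u^{-1}\beta_ku+u^{-1}\partial_{\bar w_k}u. \]
These matrices and their derivatives in $w,\bar w$ are continuous, and $\beta_k'(0,w)=\beta_k^0(w)$. Integrability gives $\partial_{\bar t}\beta'_k=0$ for $t\neq0$. By the Cauchy formula, $\beta'_k$ is smooth across $t=0$.

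We have obtained a smooth integrable $\bar\partial$-operator, that is, a holomorphic extension of the bundle, on which the metric is continuous and positive. Its sections are therefore the locally bounded holomorphic sections of $\cF$, and so the local extensions glue. Taking the limit along the rays identifies the restriction to $D\setminus T$ with $E^\circ\boxtimes\calo$.
\end{proof}

Let $j:\hat X\setminus T\to\hat X$ be the inclusion. By Theorem \ref{thm:ST}, $\hat\cF=j_*\cV$ is a reflexive coherent sheaf. Its restriction to $\PP(W)\times\{I\}$ is a coherent extension of $E^\circ$. Let $E=E_x$ be the reflexive hull of this restriction.

The reflexive extension of $B_0$ to $(V,I)$ is then $C(E)$. By Theorem \ref{thm:BS}, $\nabla_0$ extends to the regular part of $C(E)$, and makes $C(E)$ a hyperholomorphic sheaf on $V$. Its singular set is a complex cone for every $L$, so the extended connection still descends to $\PP_\HH(V)$. Thus $E$ is a quaternionic instanton. The twistor transform of $C(E)$, restricted to $\Tw(V\setminus0)$, is $q^*E$.

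\section{Homogeneity of the singularities}\label{sec:homog}

The goal of this section is the following theorem, which implies Theorem \ref{thm:A}(i).

\begin{theorem}\label{thm:cone}
Near any point of $\ell_x$, there are holomorphic coordinates $(\lambda,\zeta)\in\C\times W$ on $X$ in which $\cF\cong\zeta^*C(E)$. Here $\lambda$ is a coordinate on $\PP^1$, the line $\ell_x$ is $\{\zeta=0\}$, and $d\zeta$ is the trivialization of the normal bundle $W\otimes\calo(1)$ given by a local frame of $\calo(1)$.
\end{theorem}

In particular, $\cF$ is a locally trivial family over $\PP^1$. Its restriction to $(M,L)$ is reflexive, and so equals $F_L$.

\subsection{Lifting sections from the cone}

For a sheaf $\cG$ on $\hat X$, we write $\cG\langle m\rangle$ for its twist by the pull-back of $\calo_{\PP^1}(m)$. Let $R=\bigoplus_m R_m$ be the homogeneous coordinate ring of $\PP^1$.

\begin{lemma}\label{lem:lift}
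Let $U\subset\PP(W)$ be open. Let $\cG$ be a torsion-free coherent sheaf on a neighbourhood of $U\times\PP^1$ in $\hat X$, with $\cG|_{U\times\PP^1}=G\boxtimes\calo$. Then for $m\geq N\geq1$ the restriction map
\[ H^0\big(U\times\PP^1,(\cG/\cG(-ND))\langle m\rangle\big)\longrightarrow H^0(U,G)\otimes R_m \]
is surjective.
\end{lemma}

\begin{proof}
Fix $N$. For a sheaf $\mathcal A$ supported on $D$, consider the graded $R$-module
\[ \mathbf H^i(\mathcal A)=\bigoplus_{m\geq N}H^i(U\times\PP^1,\mathcal A\langle m\rangle). \]
By \eqref{eq:conormal}, the sheaf $\cG_k=\cG(-kD)/\cG(-(k+1)D)$ is $G(k)\boxtimes\calo(-k)$. For $0\leq k\leq N$, the Leray spectral sequence of the projection to $U$ gives
\[ \mathbf H^i(\cG_k)=H^i(U,G(k))\otimes_\C R(-k)_{\geq N}. \]
If $k<l$, every homomorphism $R(-k)_{\geq N}\to R(-l)_{\geq N}$ of degree zero vanishes, since there are no non-zero maps $\calo(-k)\to\calo(-l)$. Hence there are no non-zero homomorphisms $\mathbf H^0(\cG_k)\to\mathbf H^1(\cG_l)$ of degree zero. This does not require the cohomology of $U$ to be finite-dimensional.

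We show by induction on $l\leq N$ that $\mathbf H^0(\cG/\cG(-lD))$ is an iterated extension of the modules $\mathbf H^0(\cG_k)$, $0\leq k<l$. If this is true for $l$, the connecting homomorphism $\mathbf H^0(\cG/\cG(-lD))\to\mathbf H^1(\cG_l)$ vanishes. So the sequence
\[ 0\to\mathbf H^0(\cG_l)\to\mathbf H^0\big(\cG/\cG(-(l+1)D)\big)\to\mathbf H^0\big(\cG/\cG(-lD)\big)\to0 \]
is exact. This proves the inductive step, and also the surjectivity.
\end{proof}

The next statement is the algebraic form of the absence of bubbling.

\begin{proposition}\label{prop:nobubble}
The restriction $\hat\cF|_D$ is $E\boxtimes\calo$.
\end{proposition}

\begin{proof}
The set $T\cap D$ has codimension at least 2 in $D$, so $j_*(E^\circ\boxtimes\calo)=E\boxtimes\calo$. We get an exact sequence
\[ 0\to\hat\cF(-D)\to\hat\cF\to E\boxtimes\calo\stackrel\delta\longrightarrow\mathcal R,\qquad \mathcal R=R^1j_*\cV(-D). \]
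By Theorem \ref{thm:ST}, $\mathcal R$ is coherent. It suffices to show that $\delta$ kills the pull-back of any section $s$ of $E$ over an open set $U$.

Fix a point of $U\times\PP^1$, and a local equation $t$ of $D$. Apply Lemma \ref{lem:lift} to $\cV$ and $U\setminus S$, using an element of $R_N$ which does not vanish at this point. It shows that, for every $N$, the germ of $s$ lifts to $j_*(\cV/\cV(-ND))$. Hence $\delta(s)$ lies in the image of $R^1j_*\cV(-ND)\to\mathcal R$, which is $t^{N-1}\mathcal R$. By Krull's intersection theorem, $\delta(s)=0$.
\end{proof}

Let $\cI$ be the ideal of $\ell_x$. For $k\in\mathbb Z$, put $\cF^k=b_*(\hat\cF(-kD))$. These are coherent subsheaves of $\cF$, equal to $\cF$ outside $\ell_x$, and $\cI\cF^k\subset\cF^{k+1}$.

\begin{proposition}\label{prop:graded}
We have $\cF^0=\cF$, and $\cF^{k+1}=\cI\cF^k$ for large $k$. For all $k$,
\begin{equation}\label{eq:gr}
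\cF^k/\cF^{k+1}=H^0(E(k))\otimes\calo_{\ell_x}(-k).
\end{equation}
\end{proposition}

\begin{proof}
The bundle $\calo(-D)$ is the relatively ample tautological bundle of the blow-up, and $\ell_x$ is compact. So, for large $k$, we have $R^1b_*\hat\cF(-kD)=0$ and $\cF^{k+1}=\cI\cF^k$. These are the standard consequences of Theorems A and B for projective morphisms \cite[Ch.~IV]{BaS}.

By Proposition \ref{prop:nobubble}, the left hand side of \eqref{eq:gr} embeds in the right hand side. To prove surjectivity, apply Lemma \ref{lem:lift} with $U=\PP(W)$, $\cG=\hat\cF(-kD)\langle k\rangle$ and $G=E(k)$. It shows that
\[ b_*(\cG/\cG(-ND))\to H^0(E(k))\otimes\calo_{\ell_x} \]
is surjective for every $N$. For large $N$, the sheaf on the left is a quotient of $b_*\cG$. This proves \eqref{eq:gr}.

The sheaf $E$ is trivial on real lines which cover a dense set, so $H^0(E(k))=0$ for $k<0$. Thus $\cF^k=\cF^0$ for $k\leq0$. The quotient $\cF/\cF^0$ is killed by some power $\cI^N$. Therefore $\cF\subset\cF^{-N}=\cF^0$.
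\end{proof}

\subsection{Splitting the filtration}

Following \cite{Sim}, up to the indexing, a {\bf mixed twistor structure} is a vector bundle $\mathcal A$ on $\PP^1$ with a finite decreasing filtration by subbundles, such that $\gr^k\mathcal A=H_k\otimes\calo(-k)$ for some vector spaces $H_k$. Morphisms are maps of bundles which preserve the filtrations. The next lemma is known (see, for example, \cite[Corollary 4.5]{Ba}). We include a short proof.

\begin{lemma}\label{lem:split}
Let $U_0$ be the complement of a point in $\PP^1$. Every mixed twistor structure has a splitting $\gr\mathcal A|_{U_0}\cong\mathcal A|_{U_0}$ of its filtration, and these splittings can be chosen compatibly with all morphisms and tensor products.
\end{lemma}

\begin{proof}
We work algebraically. Cover $\PP^1$ by $U_0$ and a second affine line $U_1$. For $d\geq1$ we have $H^0(\calo(-d))=0$, so we can fix a decomposition
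\[ \Gamma(U_0\cap U_1,\calo(-d))=\Gamma(U_0,\calo(-d))\oplus\Gamma(U_1,\calo(-d))\oplus C_d. \]
Choose splittings $\phi_i:\gr\mathcal A\to\mathcal A$ over $U_i$. Write $\phi_0^{-1}\phi_1=\exp\sum_{d\geq1}\delta_d$, where $\delta_d$ lies in $\bigoplus_k\Hom(H_k,H_{k+d})\otimes\Gamma(U_0\cap U_1,\calo(-d))$.

Any other pair of splittings has the form $\phi_i\exp(a_i)$. If $a_0$ and $a_1$ have no terms of degree less than $d$, this change does not affect $\delta_1,\dots,\delta_{d-1}$, and it adds the degree $d$ part of $a_1-a_0$ to $\delta_d$. By induction on $d$, there is a unique pair $(\phi_0,\phi_1)$ for which every $\delta_d$ has coefficients in $C_d$.

By uniqueness, this pair is compatible with isomorphisms and direct sums. It is compatible with tensor products, because $\exp\delta\otimes\exp\delta'=\exp(\delta\otimes1+1\otimes\delta')$. For a morphism $f:\mathcal A\to\mathcal A'$, apply these facts to the automorphism $(a,a')\mapsto(a,a'+fa)$ of $\mathcal A\oplus\mathcal A'$. This gives $f\phi_0=\phi'_0\gr f$.
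\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
By Proposition \ref{prop:graded}, $\pi_*(\cF/\cF^N)$ is a mixed twistor structure. So is $\pi_*(\calo_X/\cI^N)$, whose graded pieces are $S^kW^*\otimes\calo(-k)$. The units, the multiplication maps and the truncation maps between these objects are morphisms.

Apply Lemma \ref{lem:split}, with $U_0$ containing the given point. Trivialize $\calo(1)$ over $U_0$, pass to the limit over $N$, and complete at the point. The filtration $\cF^k$ defines the $\cI$-adic topology. So we obtain formal coordinates $(\lambda,\zeta)$ in which the completion of $\cF$ is
\[ \Big(\bigoplus_kH^0(E(k))\Big)\otimes_{\C[\zeta]}\C[[\lambda,\zeta]]. \]

It remains to make the coordinates convergent. Choose holomorphic coordinates $(\lambda,z)$ with $\ell_x=\{z=0\}$, which induce the same trivialization of the normal bundle. Then $\zeta=z+\sum_{i,k}z_iz_k\eta_{ik}$, with formal vectors $\eta_{ik}$. Let $A(\lambda,z)$ be a minimal presentation matrix of the stalk of $\cF$, and $A_0(\zeta)$ a minimal graded presentation matrix of $\bigoplus_kH^0(E(k))$. Minimal presentations over a local ring are unique up to equivalence, so
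\[ A(\lambda,z)=\Phi\cdot A_0\Big(z+\sum_{i,k}z_iz_k\eta_{ik}\Big)\cdot\Psi \]
for some invertible formal matrices $\Phi,\Psi$. This is a system of equations which is polynomial in the unknowns $\Phi,\Psi,\eta_{ik}$, with convergent coefficients. By Artin's approximation theorem \cite{A}, it has a convergent solution with the same constant terms. This solution gives the required coordinates and isomorphism.
\end{proof}

\section{Conical sheaves and their resolution}\label{sec:conical}

\subsection{The local product structure}

We say that a reflexive sheaf $E$ on $\PP(W)$ has {\bf trivial splitting type} if its restriction to a general line is trivial. It suffices that $E$ be locally free along one line and trivial on it. Quaternionic instantons have this property. As before, $C(E)$ denotes the sheaf on $W$ defined by $\bigoplus_kH^0(E(k))$.

\begin{definition}
A reflexive sheaf $G$ on a complex manifold $Y$ is {\bf conical} if the germ of $(Y,G)$ at each singular point of $G$ is isomorphic to the germ of $(W,C(E))$ at $0$, for some $E$ of trivial splitting type.
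\end{definition}

A holomorphic vector field $\theta$ is {\bf liftable} if locally there is a $\C$-linear operator $\mathcal D$ on $G$ with $\mathcal D(fs)=\theta(f)s+f\mathcal Ds$. The liftable fields form the kernel of the map $TY\to\mathcal Ext^1(G,G)$ given by the Atiyah class. Let $c(y)$ be the codimension in $T_yY$ of the space of their values at $y$. The function $c$ is upper semicontinuous. If $G$ is pulled back by a submersion, then by flatness this space of values is the preimage of the corresponding space on the base. So $c$ is compatible with submersions.

\begin{lemma}\label{lem:product}
Let $E$ have trivial splitting type, and let $C(E)$ be singular. Let $W_0\subset W$ be the space of values at $0$ of the liftable fields, and $W'=W/W_0$. Then $C(E)$ is the pull-back, as a graded module, of a cone $C(E')$ on $W'$, where $E'$ has trivial splitting type. The function $c$ equals $\dim W'$ on $W_0$, and is smaller elsewhere.
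\end{lemma}

\begin{proof}
Let $\Gamma=\bigoplus_kH^0(E(k))$, and let $\mathcal D$ lift a field $\theta$ with $\theta(0)\neq0$. Choose linear coordinates with $\theta(0)=\partial/\partial z_1$. The homogeneous component $\mathcal D_{-1}$ of degree $-1$ is an operator on $\Gamma$ which lifts $\partial/\partial z_1$. It is locally nilpotent, because the degrees in $\Gamma$ are bounded below. Since $[\mathcal D_{-1},z_1]=1$, we have $\Gamma=\C[z_1]\otimes_\C\ker\mathcal D_{-1}$, and the kernel is a graded module over the remaining variables.

Repeating this, we find that $\Gamma$ is the pull-back of a graded module on $W'$. This module is reflexive and not free. So $\dim W'\geq3$, and the module defines a cone $C(E')$. A general line in $\PP(W)$ projects isomorphically onto a general line in $\PP(W')$, so $E'$ has trivial splitting type. For the last assertion, note that the Euler field of $W'$ is liftable, and vanishes only at $0$.
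\end{proof}

Let $G$ be conical. Then $c(y)=0$ exactly where $G$ is locally free. Near a point with $c(y)=c>0$, we have a {\bf local model}
\begin{equation}\label{eq:model}
(Y,G)\cong\big(W_0\times W',\ \pr^*C(E')\big),\qquad\dim W'=c,
\end{equation}
in which the stratum $Y_c=\{c(\cdot)=c\}$ is $W_0\times0$. In particular, $Y_c$ is a locally closed submanifold of codimension $c$.

If $f:Y\to Y_1$ is a surjective submersion and $G=f^*G_1$, then $G$ is conical if and only if $G_1$ is. One direction holds because the pull-back of a cone by a linear projection is a cone, with the same splitting type. For the other, note that in \eqref{eq:model} the tangent space to the fibre of $f$ lies in $W_0$. So a local section of $f$, followed by the projection to $W'$, is a submersion, and it pulls $C(E')$ back to $G_1$. In particular, the sheaf $E'$ in \eqref{eq:model} is conical on $\PP(W')$.

\subsection{The canonical resolution}

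\begin{lemma}\label{lem:unique}
Let $b:Y'\to Y$ be the blow-up of a connected submanifold of codimension at least 2, with exceptional divisor $D$. Let $G_1,G_2$ be reflexive sheaves on $Y'$ which are trivial on a general line in a general fibre of $D$. Then any isomorphism $G_1\cong G_2$ outside $D$ extends to $Y'$.
\end{lemma}

\begin{proof}
Put $\mathcal H=\mathcal Hom(G_1,G_2)$. The isomorphism extends to a section of $(b_*\mathcal H)^{**}$, so it is meromorphic along $D$. Suppose it has a pole of order $k>0$. Its leading coefficient is a generically non-zero section of $\mathcal H(kD)|_D$. This is impossible, since on a general line in a fibre this sheaf is a sum of copies of $\calo(-k)$. The same argument applies to the inverse.
\end{proof}

Let $G$ be conical, and suppose that $c(\cdot)\leq c$ everywhere, where $c>0$. Then $Y_c$ is a closed submanifold. Let $Y'$ be its blow-up. In a local model, $Y'=W_0\times\operatorname{Bl}_0W'$, and this manifold has a submersion onto $\PP(W')$. Extend $G|_{Y\setminus Y_c}$ to $Y'$ as the pull-back of $E'$. By Lemma \ref{lem:unique}, these local extensions glue to a sheaf $G'$.

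The sheaf $G'$ is conical, because $E'$ is, and its function $c(\cdot)$ is everywhere less than $c$. Its strata are locally pulled back from $\PP(W')$, so they are transversal to the exceptional divisor. The direct image of $G'$ is $G$. Indeed, the homogeneous sections of $C(E')$ have non-negative degree, and so they are holomorphic on the blow-up.

Perform this step for $c=\dim Y,\dots,1$. We obtain a map $\sigma:\tilde Y\to Y$ and a vector bundle $\tilde G$ on $\tilde Y$, which we call the {\bf canonical resolution} of $G$. By the transversality, the centre at step $c$ is the strict transform of the closure of $Y_c$. Let $D_c\subset\tilde Y$ be the pull-back of the exceptional divisor created at this step; it may be empty.

\begin{proposition}\label{prop:res}
The canonical resolution has the following properties.
\begin{description}
\item[(i)] It commutes with pull-back by submersions, with duals, and with complex conjugation. One has $\sigma_*\tilde G=G$.
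\item[(ii)] In the local model \eqref{eq:model}, let $(\tilde\PP,\tilde E')$ be the canonical resolution of $(\PP(W'),E')$. Then $\tilde Y$ is the product of $W_0$ and the total space of the pull-back of $\calo(-1)$ to $\tilde\PP$. The divisor $D_c$ is given by the zero section. The bundle $\tilde G$ and the divisors $D_k$, $k<c$, are pulled back from $\tilde\PP$.
\item[(iii)] The divisors $D_c$ are smooth and cross normally, and their union is $\sigma^{-1}(\Sing G)$.
\item[(iv)] For any smooth metrics, $|d\sigma^{-1}|\leq C\dist(\cdot,\Sing G)^{-1}$ locally near $\Sing G$.
\end{description}
\end{proposition}

\begin{proof}
Statement (i) holds at each step of the construction. Statement (ii) follows from (i), applied to the submersion $Y'\to\PP(W')$. Statement (iii) follows from (ii) by induction on the dimension.

For (iv), write $\sigma^{-1}$ in the local model as
\[ (u,w)\mapsto\big(u,\sigma_\PP^{-1}[w],w\big)\in W_0\times\tilde\PP\times W'. \]
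By induction, its derivative is at most $C\big(|w|\dist([w],\Sing E')\big)^{-1}$, where the distance to the empty set is taken to be $1$. It remains to note that $\dist(w,\Sing C(E'))\leq C|w|\dist([w],\Sing E')$.
\end{proof}

\subsection{The strata of a hyperholomorphic sheaf}\label{ss:strata}

\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
By Theorem \ref{thm:cone}, the sheaves $\cF$ and $F_L$ are conical. For $x\in Z$, the values of $c$ for $\cF$ at $(x,L)$ and for $F_L$ at $x$ are both equal to its value for $C(E_x)$ at $0$. So they do not depend on $L$. Hence $M_c$ is a complex submanifold of codimension $c$ in every $(M,L)$, that is, a hyperk\"ahler submanifold. Thus $c$ is even. Since $c\geq3$ on $Z$, we get $c\geq4$. The last assertion is \eqref{eq:model}.
\end{proof}

Let $(\tilde X,\tilde\cF)$ and $(\tilde M,\tilde F)$ be the canonical resolutions of $\cF$ and $F$. The strata of $\cF$ are $M_c\times\PP^1$. Since $\cF$ is locally trivial over $\PP^1$, the fibre of $(\tilde X,\tilde\cF)$ over $I$ is $(\tilde M,\tilde F)$. By Proposition \ref{prop:res}(i), $\iota$ lifts to $\tilde X$. It identifies the fibre over $-I$ with the complex conjugate of $(\tilde M,\tilde F^*)$.

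\section{Extension of the metric}\label{sec:metric}

Proposition \ref{prop:res} gives all of Theorem \ref{thm:B} except the statement about $h$. To prove that statement, we show that the map $P$ of \eqref{eq:P} has no poles near the diagonal of the resolution.

\subsection{Degenerate twistor lines}

Let $x\in M_c$ with $c>0$. We use the notation of Section \ref{sec:tangent}, and apply Lemma \ref{lem:product} to $E=E_x$. By Theorem \ref{thm:cone}, the subspace $W_0$ is $V_0=T_xM_c$ with the complex structure $I$. In particular, it is quaternionic. So $\PP(W')$ has its own involution $\tau$ and its own real lines. Let $(\tilde\PP,\tilde E')$ be the canonical resolution of $(\PP(W'),E')$.

\begin{lemma}\label{lem:fibre}
The preimage $\sigma^{-1}(\ell_x)\subset\tilde X$ is $\tilde\PP\times\PP^1$. On this manifold:
\begin{description}
\item[(i)] $\tilde\cF$ restricts to $\tilde E'\boxtimes\calo$;
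\item[(ii)] $\calo(D_c)$ restricts to the pull-back of $\calo(-1)\boxtimes\calo(1)$ from $\PP(W')\times\PP^1$;
\item[(iii)] for $k<c$, the divisor $D_k$ restricts to the pull-back of the divisor $D_k$ of $\tilde\PP$;
\item[(iv)] $\iota$ is the product of a lift of $\tau$ and the antipodal map.
\end{description}
\end{lemma}

\begin{proof}
Near $\ell_x$, the first non-trivial step of the resolution is the blow-up $(X',\cF')$ of $M_c\times\PP^1$. The normal bundle of this centre, restricted to $\ell_x$, is $W'\otimes\calo(1)$. So the preimage of $\ell_x$ in $X'$ is $\PP(W')\times\PP^1$. The exceptional divisor restricts to it as $\calo(-1)\boxtimes\calo(1)$, and $\iota$ acts on it by $\tau$ and the antipodal map.

We claim that $\cF'$ restricts to $E'\boxtimes\calo$. By Proposition \ref{prop:nobubble} and Lemma \ref{lem:unique}, in the coordinates of Theorem \ref{thm:cone} the sheaf $\hat\cF$ is the pull-back of $E$ to $\C\times\operatorname{Bl}_0W$. Outside the strict transform of $M_c\times\PP^1$, the natural map $\hat X\dashrightarrow X'$ is holomorphic. On this open set, the identity of $\cF$ therefore extends to an isomorphism between $\hat\cF$ and the pull-back of $\cF'$. Let $W_1\subset W$ be a complement to $W_0$. The submanifold $\PP(W_1)\times\PP^1\subset D$ lies in this open set, and maps isomorphically onto $\PP(W')\times\PP^1$. On it, $\hat\cF$ restricts to $E|_{\PP(W_1)}\boxtimes\calo=E'\boxtimes\calo$. This proves the claim.

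Locally over $\PP^1$, the sheaf $\cF'$ is the pull-back of $E'$ by a submersion, and the restriction of this submersion to $\PP(W')\times\PP^1$ is again a submersion. Hence the remaining steps restrict to the canonical resolution of $E'\boxtimes\calo$ on $\PP(W')\times\PP^1$. This resolution is $(\tilde\PP\times\PP^1,\tilde E'\boxtimes\calo)$, which gives (i)--(iii). Statement (iv) holds on a dense open set, and hence everywhere.
\end{proof}

\begin{definition}
A {\bf degenerate twistor line} over $x$ is an effective 1-cycle $\Gamma$ in $\sigma^{-1}(\ell_x)$ such that
\begin{description}
\item[(a)] $\Gamma$ has degree one over $\ell_x$, and $\Gamma\cdot D_k=0$ for all $k$;
\item[(b)] the support of $\Gamma$ is connected, and contains a pair of points $p$ and $\iota p$.
\end{description}
\end{definition}

\begin{proposition}\label{prop:trivial}
The bundle $\tilde\cF$ is trivial on every irreducible component of a degenerate twistor line.
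\end{proposition}

\begin{proof}
We use induction on $c=c(x)$, for all hyperholomorphic sheaves at once. If $c=0$, then $\Gamma=\ell_x$ and there is nothing to prove.

Let $c>0$, and let $\Gamma'$ be the push-forward of $\Gamma$ to $\tilde\PP$. By Lemma \ref{lem:fibre}(ii), the equation $\Gamma\cdot D_c=0$ says that the push-forward of $\Gamma'$ to $\PP(W')$ has degree one. In particular, $\Gamma'\neq0$. Since $\Gamma$ is connected, the support of $\Gamma'$ is the image of the support of $\Gamma$, and it maps onto a line $\ell\subset\PP(W')$. By (b), $\ell$ contains a pair of points $w$ and $\tau w$. These points are distinct, so $\ell$ is a real line.

Now consider the hyperholomorphic sheaf $C(E)$ on the flat manifold $V\setminus V_0$. Its twistor transform is the pull-back of $E'$ by the submersion
\[ q':\Tw(V\setminus V_0)\to\PP(W'). \]
Choose $v\in V\setminus V_0$ such that $q'$ maps $\ell_v$ isomorphically onto $\ell$. By Proposition \ref{prop:res}(i), the preimage of $\ell_v$ in the canonical resolution is isomorphic to the preimage of $\ell$ in $\tilde\PP$. This isomorphism respects the resolved bundles and the line bundles $\calo(D_k)$. Since $q'\iota=\tau q'$, it also respects the involutions.

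In this way $\Gamma'$ becomes a degenerate twistor line over $v$. Indeed, it has degree one over $\ell_v$. For $k<c$, we have $\Gamma'\cdot D_k=\Gamma\cdot D_k=0$ by Lemma \ref{lem:fibre}(iii), and the other divisors are empty over $V\setminus V_0$. Condition (b) follows from Lemma \ref{lem:fibre}(iv).

By Lemma \ref{lem:product}, $c(v)<c$. So, by induction, $\tilde E'$ is trivial on the components of $\Gamma'$. Each component of $\Gamma$ maps to a point or to a component of $\Gamma'$, and Lemma \ref{lem:fibre}(i) finishes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $p\in\tilde M$ and $x=\sigma(p)$. Take $\Sec$ as in Subsection \ref{ss:mero}, and let $\tilde\Sec$ be its preimage in $\tilde M\times\overline{\tilde M}$. We regard $\Sec^\circ$ as the complement of a proper analytic subset in $\tilde\Sec$. A local frame of $\tilde F$ near $p$ is expressed meromorphically through sections of $F$. So, by Lemma \ref{lem:mero}, in such a frame $P$ is a matrix of meromorphic functions near $(p,p)$.

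Let $\gamma=(\gamma_1,\gamma_2):\Delta\to\tilde\Sec$ be a holomorphic disc with $\gamma(0)=(p,p)$ and $\gamma(\Delta\setminus0)\subset\Sec^\circ$. We claim that $\gamma^*P$ extends to an isomorphism at $0$.

The disc defines a family of sections $\Delta\times\PP^1\to X$. The central section is $\ell_x$, and the others miss $\Sing\cF$. After finitely many blow-ups of points over $0\in\Delta$, we obtain a surface $\mathcal Y\to\Delta\times\PP^1$ on which this family lifts to a holomorphic map $f:\mathcal Y\to\tilde X$. Let $\mathcal Y_0$ be the central fibre, taken with its multiplicities, and put $\Gamma=f_*\mathcal Y_0$.

The cycle $\Gamma$ has degree one over $\ell_x$. The divisor $f^*D_k$ is supported in $\mathcal Y_0$, so $\Gamma\cdot D_k=\mathcal Y_0\cdot f^*D_k=0$. The support of $\Gamma$ is the connected set $f(\mathcal Y_0)$. On the strict transforms of $\Delta\times\{I\}$ and $\Delta\times\{-I\}$, the map $f$ coincides with $\gamma_1$ and $\gamma_2$. So the support contains $p$ and $\iota p$. Thus $\Gamma$ is a degenerate twistor line. By Proposition \ref{prop:trivial}, $f^*\tilde\cF$ is trivial on every component of $\mathcal Y_0$.

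A bundle which is trivial on a $(-1)$-curve descends to a bundle on the contraction. This follows from the theorem on formal functions, since $H^1(\PP^1,\calo(k))=0$ for $k\geq0$. Contracting the exceptional curves one at a time, we find that $f^*\tilde\cF$ comes from a bundle on $\Delta\times\PP^1$ which is trivial on all the fibres. Such a bundle is pulled back from $\Delta$. Its restrictions to the two sections are $\gamma_1^*\tilde F$ and $\gamma_2^*\overline{\tilde F^*}$, so these bundles are canonically isomorphic. Over $\Delta\setminus0$, this isomorphism is $\gamma^*P$. The claim is proven.

Suppose that an entry of $P$ or of $P^{-1}$ is not holomorphic at $(p,p)$. Then its graph contains the point $((p,p),\infty)$. Choose a holomorphic disc in the graph, centred at this point, whose other points lie over $\Sec^\circ$. Its projection to $\tilde\Sec$ contradicts the claim.

Hence $P$ is holomorphic and invertible near $(p,p)$. Its restriction to the diagonal is a real analytic, non-degenerate sesquilinear form on $\tilde F$, which equals $h$ on a dense set. By continuity, it is Hermitian and positive definite.
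\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
(i) The form $\Theta$ is the pull-back by $\sigma^{-1}$ of the smooth curvature of $(\tilde F,h)$. So the estimate follows from Proposition \ref{prop:res}(iv). It shows that the rescaled curvatures are locally bounded outside the tangent cone of $Z$, which means that there is no bubbling.

The analytic set $Z$ has real codimension at least 8, so $\dist(\cdot,Z)^{-2p}$ is locally integrable for $p<4$. For the cone over the basic instanton on $\HH\PP^1=S^4$, the norm $|\Theta|$ is a non-zero multiple of $r^{-2}$ on $\mathbb R^8$. This shows that neither exponent can be improved.

(ii) Let $\phi$ be an invariant polynomial. The form $\phi(\Theta)$ extends to a smooth closed form on $\tilde M$. For any test form $\psi$ on $M$, the integral of $\phi(\Theta)\wedge\psi$ over $M\setminus Z$ can be computed on $\tilde M$, and so it converges absolutely. Thus $\phi(\Theta)$ is locally integrable, and as a current it is the push-forward of a smooth closed form. If $\phi$ has degree $k$, this current has type $(k,k)$ for every induced complex structure. On a compact $M$, its class is therefore $SU(2)$-invariant.
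\end{proof}

\begin{remark}
The results also apply to an admissible Yang--Mills connection for which only the trace-free part of the curvature is $SU(2)$-invariant, including connections on twisted sheaves. The metric on $\det F$ is smooth by \cite[Theorem 2]{BS}, so tensoring with a local root of $\det F^*$ gives a hyperholomorphic sheaf. The canonical resolution is local, and commutes with tensoring by line bundles.
\end{remark}

\end{document}
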